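# Removing the square from the Kapovich–Millson saturation theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a simple, simply connected complex group, and let $\lambda_1,\dots,\lambda_n$ be dominant weights whose sum lies in the root lattice. We prove that if $V(N\lambda_1)\otimes\cdots\otimes V(N\lambda_n)$ has a nonzero invariant for some $N\ge1$, then it has one for some $N\le 6$. More precisely, $N$ can be taken no larger than the largest coefficient of the highest root. This lowers the known saturation factors of $E_6,E_7,E_8,F_4$ from $36,144,3600,144$ to $6,12,60,12$. For $E_6$ and $E_7$ we also show that, if one weight is regular, changing it by at most one root produces an invariant with no dilation. The same method proves saturation for all refined Littlewood–Richardson coefficients in type $A$.

## 1. Introduction

Let $G$ be a simple, simply connected complex algebraic group of rank $r$, with a maximal torus and Borel subgroup $T\subset B$. Let $W$ be the Weyl group, $P$ the weight lattice and $Q$ the root lattice. We write $\alpha_j$ for the simple roots, $\omega_j$ for the fundamental weights, and $\rho=\sum\omega_j$. For $n$-tuples $\boldsymbol\lambda=(\lambda_1,\dots,\lambda_n)$ of dominant weights, put

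$$\mathcal S=\{\boldsymbol\lambda:\ (V(\lambda_1)\otimes\cdots\otimes V(\lambda_n))^G\neq0\},$$

$$\overline{\mathcal S}=\{\boldsymbol\lambda:\ \textstyle\sum_i\lambda_i\in Q\ \text{ and }\ N\boldsymbol\lambda\in\mathcal S\text{ for some }N\ge1\}.$$

The set $\mathcal S$ is a semigroup contained in $\overline{\mathcal S}$. An integer $k\ge 1$ is a *saturation factor* if $k\overline{\mathcal S}\subset\mathcal S$. Kapovich and Millson [KM1, KM2] conjectured, for $n=3$, that $1$ is a saturation factor when $G$ is simply laced, and that $2$ always is.

Write the highest root of the dual root system as $\sum m_j\alpha_j^\vee$. Put $m_0=1$, $m_G=\max m_j$ and $k_G=\operatorname{lcm}(m_j)$. The highest root of $G$ itself gives the same numbers $m_G$ and $k_G$. In every type $\{m_0,\dots,m_r\}=\{1,\dots,m_G\}$.

### Previous results

For $n=3$, the best results known to me are the following.

- Factor $1$ holds in type $A$ (Knutson–Tao [KT]), for $\mathrm{Spin}(8)$ (Kapovich–Kumar–Millson [KKM]), and for $\mathrm{Spin}(10)$ and $\mathrm{Spin}(12)$ (Kiers [Ki]). I also recall a 2026 announcement by OpenAI of factor $1$ for all even spin groups. I have not been able to consult it, and nothing here depends on it.
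- Factor $2$ holds for the symplectic and special orthogonal groups (Belkale–Kumar [BK], Sam [Sa]), for the odd spin groups (Hong–Shen [HS]), and for $G_2$ [KM1].
- Factor $k_G^2$ holds for every $G$ (Kapovich–Millson [KM2]). This is the best bound I know of for $E_6$, $E_7$, $E_8$ and $F_4$.

The intermediate conjecture that $k_G^2$ can be replaced by $k_G$ is also due to Kapovich and Millson; see [BCGR].

### New results

We prove that intermediate conjecture, in a sharper form and for any number of factors.

**Theorem 1.** *For every $G$, every $n$ and every $\boldsymbol\lambda\in\overline{\mathcal S}$, there is $d\in\{1,\dots,m_G\}$ with $d\boldsymbol\lambda\in\mathcal S$. In particular, $k_G$ is a saturation factor.*

| $G$ | previous factor | new factor | bound on $d$ |
|---|---|---|---|
| $E_6$ | 36 | 6 | 3 |
| $E_7$ | 144 | 12 | 4 |
| $E_8$ | 3600 | 60 | 6 |
| $F_4$ | 144 | 12 | 4 |

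In type $E$ we also obtain statements with no dilation. There we normalize the roots to have $|\alpha|^2=2$, and we use Bourbaki's numbering.

**Theorem 2.** *Let $G$ be of type $E_6$, $E_7$ or $E_8$, and let $\boldsymbol\lambda\in\overline{\mathcal S}$.*

*(a) If $\lambda_n$ is regular, there is $\gamma\in Q$ such that $\lambda_n+\gamma$ is dominant and*
$$(\lambda_1,\dots,\lambda_{n-1},\lambda_n+\gamma)\in\mathcal S.$$
*For $E_6$ and $E_7$, $\gamma$ can be taken to be zero or a root. For $E_8$, it can be taken with $|\gamma|^2\le4$.*

*(b) Let $\zeta$ be the highest root for $E_6$ and $E_7$, and let $\zeta=\omega_1$ for $E_8$. If $n\ge3$, then, with no regularity assumption,*
$$\boldsymbol\lambda+(\zeta,3\rho,3\rho,0,\dots,0)\in\mathcal S.$$

Theorem 1 is a special case of a geometric statement. Let $\mathcal L(\lambda)$ be the pullback of $\mathcal O(1)$ under $G/B\to\mathbb P(V(\lambda))$, so that $H^0(G/B,\mathcal L(\lambda))=V(\lambda)^*$.

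**Theorem 3.** *Let $Z$ be an irreducible normal projective $G$-variety with equivariant morphisms $f_1,\dots,f_n:Z\to G/B$. For dominant weights $\lambda_i$, put $\mathcal L(\boldsymbol\lambda)=\bigotimes_i f_i^*\mathcal L(\lambda_i)$. Suppose that $\sum\lambda_i\in Q$ and that $H^0(Z,\mathcal L(N\boldsymbol\lambda))^G\ne0$ for some $N\ge1$. Then $H^0(Z,\mathcal L(d\boldsymbol\lambda))^G\neq0$ for some $d\in\{1,\dots,m_G\}$.*

For $w\in W$, the Kostant–Kumar module $K(\lambda,w,\mu)\subset V(\lambda)\otimes V(\mu)$ is the submodule generated by the product $v_\lambda\otimes v_{w\mu}$ of extremal weight vectors. Let $c_{\lambda\mu}^\nu(w)$ be the multiplicity of $V(\nu)$ in it. Kushwaha, Raghavan and Viswanath [KRV] proved that these refined coefficients are saturated in type $A$ when $w$ is $312$-avoiding, $231$-avoiding, or a commuting product of such permutations. They conjectured that every $w$, in every type, has some saturation factor.

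**Corollary 4.** *Let $w\in W$ and $\lambda+\mu-\nu\in Q$. If $c_{N\lambda,N\mu}^{N\nu}(w)>0$ for some $N\ge 1$, then $c_{d\lambda,d\mu}^{d\nu}(w)>0$ for some $d\in\{1,\dots,m_G\}$, and also for $d=k_G$. In type $A$, saturation therefore holds for every permutation $w$.*

I do not prove the factor-one conjecture in type $E$. For ordinary triple tensor products, the improvement claimed in Theorem 1 concerns the four groups in the table.

### Method and credit

Kapovich and Millson lose one factor $k_G$ in constructing a triangle with special vertices in a building. They lose a second in passing from that triangle to a tensor invariant. We avoid the second loss by working in the cone over the Tits building of $G$ over the *function field* of $Z$. There, a closed polygon with integral, $G$-invariant vertices directly produces an invariant effective divisor (Proposition 10). This is the new step.

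The return map of §3, its fixed point theorem, and the passage from a fixed point to a fixed vertex are ideas of Kapovich, Leeb and Millson [KLM1, KLM2]. We prove the equivariant version that we need. The addition law on the cone is studied by Cornut [Co]. The inequality in Lemma 9 is the convexity property familiar from Mirković–Vilonen polytopes [Ka].

## 2. The cone over the Tits building

Let $K$ be a field containing $\mathbb C$. Give $E=P\otimes\mathbb R$ a $W$-invariant inner product $(\ ,\ )$. Let $E^+$ be the closed dominant chamber, and let $\mu^+$ denote the dominant conjugate of $\mu\in E$. Choose representatives $\dot w\in G(\mathbb C)$ for the elements $w\in W$.

For $\mu\in E$, let $G_\mu$ be the parabolic subgroup generated by $T$ and the root subgroups $U_\alpha$ with $(\mu,\alpha)\ge0$. Define

$$\mathcal V=(G(K)\times E)/\sim,\qquad (g,\mu)\sim(gp\dot w^{-1},w\mu)\quad\text{for }p\in G_\mu(K),\ w\in W.$$

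Write $g\cdot\mu$ for the class of $(g,\mu)$. The maps $\mu\mapsto g\cdot\mu$ are the *charts*, their images are the *apartments*, and the sets $g\cdot E^+$ are the *sectors*.

The origin is $o=1\cdot0$. The *type* of $x=g\cdot\mu$ is $x^+=\mu^+$, and $x$ is *integral* if $x^+\in P$. For $t>0$ we put $tx=g\cdot(t\mu)$.

The space $\mathcal V$ is the Euclidean cone over the spherical building of $G(K)$. We use the following standard facts; see [Co] and [BH, Chapters I.5, II.3, II.10A].

**(B1)** Any two sectors lie in a common apartment.

**(B2)** If $x=g\cdot\mu=g'\cdot\mu'$ and $y=g\cdot\nu=g'\cdot\nu'$, then there is $w\in W$ with $\mu'=w\mu$ and $\nu'=w\nu$. Consequently $g^{-1}g'\dot w\in(G_\mu\cap G_\nu)(K)$.

**(B3)** There is a complete CAT(0) metric $\operatorname{dist}$ on $\mathcal V$ for which every chart is an isometric embedding. The type map is $1$-Lipschitz.

### Addition

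For points $x=g\cdot\mu$ and $y=g\cdot\nu$ in a common chart, put

$$x+y=g\cdot(\mu+\nu),\qquad\langle x,y\rangle=(\mu,\nu).$$

The algebraic group $G_\mu\cap G_\nu$ is generated by $T$ and the root subgroups it contains. Hence it lies in $G_{\mu+\nu}$. By (B2), both definitions are independent of the chart. Addition is not associative in general, but it satisfies $t(x+y)=tx+ty$.

**Lemma 5.** *For $\xi\in\mathcal V$, the map $x\mapsto x+\xi$ is $1$-Lipschitz and moves every point by the distance $|\xi^+|$.*

*Proof.* The second assertion is clear. For the first, cut a segment $[x,y]$ in an apartment into finitely many pieces, each lying in a sector. By (B1), each piece lies in an apartment containing $\xi$, and on that apartment the map is a translation. So the image of $[x,y]$ is a path of the same length. ∎

### Simplices and colours

The hyperplanes $\{\mu:\mu(\alpha^\vee)=k\}$, for roots $\alpha$ and integers $k$, triangulate $E$. The closed simplex with vertices
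$$0,\ \omega_1/m_1,\ \dots,\ \omega_r/m_r$$
is a strict fundamental domain for $W\ltimes Q$. Thus each vertex of the triangulation has a *colour* $j\in\{0,\dots,r\}$, recording its orbit. The vertices of a simplex have distinct colours. If $\mu$ is a vertex of colour $j$, then $m_j\mu\in P$.

Translation by $\lambda\in P$ preserves the triangulation. It normalizes $W\ltimes Q$, because $\lambda-w\lambda\in Q$ for all $w$. This defines an action of $P/Q$ on the set of colours.

Let $\sigma(\mu)$ be the smallest closed simplex containing $\mu$. For $\nu\in\sigma(\mu)$, the inequality $(\mu,\alpha)\ge0$ implies $(\nu,\alpha)\ge0$, so $G_\mu\subset G_\nu$. Therefore the set
$$\sigma(x)=g\cdot\sigma(\mu),\qquad x=g\cdot\mu,$$
depends only on $x$, and it lies in every apartment containing $x$. In this way simplices, vertices and colours are defined on $\mathcal V$. Computing in a chart containing $x$ and $\xi$ gives the following.

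**Lemma 6.** *If $\xi$ is integral, adding $\xi$ maps $\sigma(x)$ isometrically onto $\sigma(x+\xi)$. It permutes colours by the class of $\xi^+$ in $P/Q$.* ∎

An *automorphism* of $\mathcal V$ will mean a bijection whose composite with every chart is a chart. Automorphisms fix $o$ and preserve the metric, addition, simplices and colours.

## 3. A fixed vertex

Call a tuple $(\xi_1,\dots,\xi_n)$ in $\mathcal V$ *semistable* if
$$\sum_i\langle\eta,\xi_i\rangle\le0$$
whenever the type of $\eta\in\mathcal V$ is a positive multiple of a fundamental weight. Define the *return map* $\Psi:\mathcal V\to\mathcal V$ by

$$x_0=x,\qquad x_i=x_{i-1}+\xi_i,\qquad\Psi(x)=x_n.$$

It is $1$-Lipschitz by Lemma 5.

**Proposition 7.** *Suppose that $(\xi_1,\dots,\xi_n)$ is semistable, that each $\xi_i$ is integral, and that $\sum\xi_i^+\in Q$. Then there is a vertex of $\mathcal V$ fixed by $\Psi$ and by every automorphism that fixes all the $\xi_i$.*

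*Proof.* **Step 1: the orbit of $o$ is bounded.**

Define $\varpi_j\in E$ by $(\alpha_i,\varpi_j)=\delta_{ij}$. It is a positive multiple of $\omega_j$. Put $\varpi=\sum_j\varpi_j$ and $\ell=\sum_i|\xi_i^+|$, and fix
$$R>\ell\,\max_j\bigl(|\varpi_j|\,|\alpha_j|^2+|\alpha_j|\bigr).$$
For $x\in\mathcal V$ write
$$R\varpi-x^+=\sum_jc_j(x)\alpha_j,\qquad c_j(x)=(R\varpi-x^+,\varpi_j).$$

Let $\Omega=\{x:c_j(x)\ge0\text{ for all }j\}$. This set contains $o$. It is bounded, since $x\in\Omega$ implies $(R\varpi-x^+,x^+)\ge0$, and hence $|x^+|\le R|\varpi|$. We show that $\Psi(\Omega)\subset\Omega$.

Suppose instead that $x\in\Omega$ and $c_j(\Psi x)<0$ for some $j$. All the points $x_0,\dots,x_n$ lie in the closed ball $\mathcal B$ of radius $\ell$ about $x$. Hence $c_j(x)\le\ell|\varpi_j|$. Since $c_k(x)\ge 0$ and $(\alpha_k,\alpha_j)\le0$ for $k\neq j$, we get
$$(x^+,\alpha_j)\ \ge\ R-c_j(x)|\alpha_j|^2\ >\ \ell|\alpha_j|.$$
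It follows that $(y^+,\alpha_j)>0$ for every $y\in\mathcal B$.

For $y=g\cdot y^+\in\mathcal B$, put $\eta(y)=g\cdot\varpi_j$. The inequality $(y^+,\alpha_j)>0$ gives $G_{y^+}\subset G_{\varpi_j}$. So $\eta(y)$ is independent of $g$, and it lies in every apartment containing $y$.

The function $y\mapsto\eta(y)$ is constant on the intersection of $\mathcal B$ with any sector. Subdividing $[x,y]$ as in Lemma 5 shows that it is constant on $\mathcal B$. Call its value $\eta$. Then
$$c_j(y)=R(\varpi,\varpi_j)-\langle y,\eta\rangle\qquad(y\in\mathcal B).$$

An apartment containing $x_{i-1}$ and $\xi_i$ also contains $x_i$ and $\eta=\eta(x_{i-1})$. Therefore
$$\langle x_i,\eta\rangle=\langle x_{i-1},\eta\rangle+\langle\xi_i,\eta\rangle.$$
Summing over $i$ and using semistability gives $c_j(\Psi x)\ge c_j(x)\ge0$, a contradiction.

**Step 2: a canonical fixed point.**

By Step 1, the function
$$F(x)=\limsup_{k\to\infty}\ \operatorname{dist}(x,\Psi^ko)^2$$
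is finite. It is continuous, since $\sqrt F$ is $1$-Lipschitz. If $c$ is the midpoint of $[x,y]$, the CAT(0) inequality gives
$$F(c)\le\tfrac12F(x)+\tfrac12F(y)-\tfrac14\operatorname{dist}(x,y)^2.$$
Thus every minimizing sequence is Cauchy, and $F$ has a unique minimizer $p$.

Since $\Psi$ is $1$-Lipschitz, $F(\Psi p)\le F(p)$. Hence $\Psi p=p$. An automorphism fixing all the $\xi_i$ fixes every point $\Psi^ko$. It therefore preserves $F$ and fixes $p$.

**Step 3: a fixed vertex.**

By Lemma 6, $\Psi$ maps $\sigma(p)$ onto itself. It preserves colours because $\sum\xi_i^+\in Q$. So it fixes every vertex of $\sigma(p)$. An automorphism fixing $p$ also preserves $\sigma(p)$ and colours, so it too fixes every vertex of $\sigma(p)$. Any one of these vertices has the required properties. ∎

## 4. From closed polygons to invariant sections

Let $Z$ and $f_1,\dots,f_n$ be as in Theorem 3. From now on $K=\mathbb C(Z)$, and we regard elements of $G(K)$ as rational maps from $Z$ to $G$.

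For each $\mu\in P$, fix a nonzero vector $v_\mu\in V(\mu^+)$ of weight $\mu$. The group $G_\mu$ acts on the line $\mathbb Cv_\mu$ by a character $\chi_\mu$ extending $\mu$. Also $\dot wv_\mu\in\mathbb C^*v_{w\mu}$. Thus, for an integral point $x=g\cdot\mu$, the line
$$K\,gv_\mu\subset V(x^+)\otimes K$$
depends only on $x$.

### Invariant points

For $a\in G(\mathbb C)$ and $g\in G(K)$, put
$$(a\star g)(z)=a\,g(a^{-1}z),\qquad a\star(g\cdot\mu)=(a\star g)\cdot\mu.$$
The groups $G_\mu$ and the elements $\dot w$ are defined over $\mathbb C$. So this is a well-defined action of $G(\mathbb C)$ on $\mathcal V$ by automorphisms. We call its fixed points *invariant*. Sums and positive multiples of invariant points are invariant.

The fibration $G\to G/B$ is Zariski locally trivial, so each $f_i$ lifts to some $g_i\in G(K)$. Put
$$\xi_i(\kappa)=g_i\cdot\kappa\qquad(\kappa\in E^+).$$
Equivariance of $f_i$ means that $a\star g_i\in g_iB(K)$. Since $B\subset G_\kappa$, all the points $\xi_i(\kappa)$ are invariant.

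The next lemma is the easy direction of the Hilbert–Mumford criterion, applied at the generic point of $Z$.

**Lemma 8.** *If $H^0(Z,\mathcal L(N\boldsymbol\lambda))^G\neq0$ for some $N\ge1$, then $(\xi_1(\lambda_1),\dots,\xi_n(\lambda_n))$ is semistable.*

*Proof.* Write $\xi_i=\xi_i(\lambda_i)$ and $V=\bigotimes V(\lambda_i)$. The total space $\mathbb L$ of $\mathcal L(\boldsymbol\lambda)^{-1}$ is a closed subvariety of $Z\times V$. A nonzero invariant section of $\mathcal L(N\boldsymbol\lambda)$ is an invariant regular function $s$ on $\mathbb L$, homogeneous of degree $N$ on the fibres.

Let $z\in Z(K)$ be the generic point and let $b=\bigotimes g_iv_{\lambda_i}$. Then $(z,b)\in\mathbb L(K)$ and $s(z,b)\neq0$.

Suppose that $\eta=g\cdot\varpi_j$ satisfies $\sum_i\langle\eta,\xi_i\rangle>0$. Choose a cocharacter $\tau_0$ of $T$ whose pairing with each $\mu\in P$ is $c\,(\mu,\varpi_j)$, for some constant $c>0$. Put $\tau=g\tau_0g^{-1}$, a cocharacter defined over $K$.

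For each $i$, a chart containing $\eta$ and $\xi_i$ lets us write
$$\xi_i=gp_i\cdot\nu_i,\qquad p_i\in G_{\varpi_j}(K),\qquad(\nu_i,\varpi_j)=\langle\eta,\xi_i\rangle.$$
The vector $g_iv_{\lambda_i}$ is proportional to $gp_iv_{\nu_i}$. The group $G_{\varpi_j}$ does not lower $\tau_0$-weights. So every $\tau$-weight occurring in $g_iv_{\lambda_i}$ is at least $c\langle\eta,\xi_i\rangle$. Hence all $\tau$-weights occurring in $b$ are positive.

Since $Z$ is projective, the map $t\mapsto\tau(t)(z,b)$ extends to a morphism $\mathbb A^1_K\to\mathbb L_K$ sending $0$ into the zero section. The invariant function $s$ is constant along it. Thus $s(z,b)=0$, a contradiction. ∎

### The divisor of a sum

Let $V$ be a finite-dimensional complex vector space and $0\ne b\in V\otimes K$. For a prime divisor $Y\subset Z$, let $\operatorname{ord}_Y(b)$ be the minimum order along $Y$ of the coordinates of $b$ in a $\mathbb C$-basis of $V$. This does not depend on the basis. Put
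$$\operatorname{div}(b)=\sum_Y\operatorname{ord}_Y(b)\,Y.$$

For an integral point $x=g\cdot\mu$, the divisor class
$$\operatorname{cl}(x)=-[\operatorname{div}(gv_\mu)]\in\operatorname{Cl}(Z)$$
depends only on $x$. For a dominant weight $\kappa$, the vector $g_iv_\kappa$ is a rational section of the line subbundle $f_i^*\mathcal L(\kappa)^{-1}\subset V(\kappa)\otimes\mathcal O_Z$. Its divisor as such a section is $\operatorname{div}(g_iv_\kappa)$. Therefore

$$\operatorname{cl}(\xi_i(\kappa))=[f_i^*\mathcal L(\kappa)].\tag{1}$$

**Lemma 9.** *For integral points $x=g\cdot\mu$ and $y=g\cdot\nu$, the Weil divisor*
$$D(x,y)=\operatorname{div}(gv_{\mu+\nu})-\operatorname{div}(gv_\mu)-\operatorname{div}(gv_\nu)$$
*depends only on $x$ and $y$. It is effective, and its class is $\operatorname{cl}(x)+\operatorname{cl}(y)-\operatorname{cl}(x+y)$. If $x$ and $y$ are invariant, then $D(x,y)$ is $G(\mathbb C)$-invariant.*

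*Proof.* By (B2), there are two changes of chart to consider. A change by some $\dot w$ multiplies the three vectors by nonzero complex constants. Replacing $g$ by $gp$, with $p\in(G_\mu\cap G_\nu)(K)$, multiplies them by $\chi_{\mu+\nu}(p)$, $\chi_\mu(p)$ and $\chi_\nu(p)$. The characters $\chi_{\mu+\nu}$ and $\chi_\mu\chi_\nu$ of $G_\mu\cap G_\nu$ agree on $T$ and on root subgroups, so they are equal. Hence $D(x,y)$ is well defined.

The formula for the class is immediate. For $a\in G(\mathbb C)$, the divisor $\operatorname{div}((a\star g)v_\mu)$ is the translate of $\operatorname{div}(gv_\mu)$ by $a$. Thus $D(a\star x,a\star y)=aD(x,y)$, which gives the last assertion.

To prove effectivity, fix a prime divisor $Y$. Since $Z$ is normal, the local ring $\mathcal O$ at $Y$ is a discrete valuation ring. Choose a Borel subgroup $B'=TU'$ for which $\mu+\nu$ is dominant.

We have $G(K)=G(\mathcal O)B'(K)$, because $G/B'$ is projective and $G\to G/B'$ is locally trivial. Write
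$$g=htu,\qquad h\in G(\mathcal O),\quad t\in T(K),\quad u\in U'(K).$$
The element $h$ preserves $\operatorname{ord}_Y$ on every representation. For any $\kappa\in P$, the weight-$\kappa$ component of $tuv_\kappa$ is $\kappa(t)v_\kappa$. Therefore
$$\operatorname{ord}_Y(gv_\kappa)\le\operatorname{ord}_Y\kappa(t).$$
Equality holds for $\kappa=\mu+\nu$, since $u$ fixes $v_{\mu+\nu}$. It follows that
$$\operatorname{ord}_Y(gv_{\mu+\nu})=\operatorname{ord}_Y\mu(t)+\operatorname{ord}_Y\nu(t)\ \ge\ \operatorname{ord}_Y(gv_\mu)+\operatorname{ord}_Y(gv_\nu).$$
∎

**Proposition 10.** *Let $\kappa_1,\dots,\kappa_n$ be dominant weights and let $y_0\in\mathcal V$ be an invariant integral point. Put $y_i=y_{i-1}+\xi_i(\kappa_i)$. If $y_n=y_0$, then $H^0(Z,\mathcal L(\boldsymbol\kappa))^G\neq0$.*

*Proof.* All the $y_i$ are invariant and integral. By Lemma 9, the divisor
$$D=\sum_{i=1}^nD\bigl(y_{i-1},\xi_i(\kappa_i)\bigr)$$
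is effective and invariant. Its class telescopes, and (1) gives
$$[D]=\operatorname{cl}(y_0)-\operatorname{cl}(y_n)+\sum_i\operatorname{cl}(\xi_i(\kappa_i))=[\mathcal L(\boldsymbol\kappa)].$$

So $D$ is the divisor of a nonzero rational section $s$ of $\mathcal L(\boldsymbol\kappa)$. This section is regular because $D$ is effective and $Z$ is normal.

For $a\in G(\mathbb C)$, the rational function $(as)/s$ has divisor zero. It is therefore constant on the normal projective variety $Z$. Thus $G$ acts on $\mathbb Cs$ by a character, which is trivial since $G$ is simple. ∎

## 5. Proofs of Theorems 1 and 3 and Corollary 4

**Proof of Theorem 3.** Put $\xi_i=\xi_i(\lambda_i)$. These points are integral and invariant, and they form a semistable tuple by Lemma 8. Proposition 7 gives an invariant vertex $x_0$ such that

$$x_i=x_{i-1}+\xi_i(\lambda_i)\quad(1\le i\le n),\qquad x_n=x_0.\tag{2}$$

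Let $j$ be the colour of $x_0$, and put $d=m_j$. Then $dx_0$ is invariant and integral. Scaling (2) gives
$$dx_i=dx_{i-1}+\xi_i(d\lambda_i),\qquad dx_n=dx_0.$$
Proposition 10 now gives $H^0(Z,\mathcal L(d\boldsymbol\lambda))^G\ne0$. ∎

Since $d$ divides $k_G$, a power of this section is a nonzero invariant section of $\mathcal L(k_G\boldsymbol\lambda)$.

**Proof of Theorem 1.** Apply Theorem 3 to $Z=(G/B)^n$ with its $n$ projections. Here $H^0(Z,\mathcal L(\boldsymbol\kappa))$ is the dual of $\bigotimes V(\kappa_i)$. So it has a nonzero invariant exactly when $\boldsymbol\kappa\in\mathcal S$. ∎

**Proof of Corollary 4.** Let $\mathcal X_w$ be the closure of the $G$-orbit of $(B,\dot wB)$ in $(G/B)^2$. It is a locally trivial bundle over $G/B$ with a Schubert variety as fibre, so it is irreducible and normal. By a theorem of Kumar ([Ku]; see also [BrK, Chapter 3]),
$$H^0\bigl(\mathcal X_w,\mathcal L(\lambda)\boxtimes\mathcal L(\mu)\bigr)\cong K(\lambda,w,\mu)^*$$
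for all dominant weights $\lambda,\mu$.

Take $Z=\mathcal X_w\times G/B$ with its three maps to $G/B$, and let $\nu^*$ be the highest weight of $V(\nu)^*$. Then
$$\dim H^0(Z,\mathcal L(\lambda,\mu,\nu^*))^G=c_{\lambda\mu}^\nu(w).$$
Moreover $\lambda+\mu+\nu^*\equiv\lambda+\mu-\nu$ modulo $Q$. Now apply Theorem 3 and the sentence following its proof. In type $A$ we have $m_G=1$. ∎

## 6. Proof of Theorem 2

Take $Z=(G/B)^n$ and the closed polygon (2). All the $x_i$ are invariant vertices. Instead of dilating this polygon, we move it to a neighbouring integral polygon.

Since $|\alpha|^2=2$, we identify $\alpha^\vee$ with $\alpha$. Every simplex lies between two consecutive hyperplanes $(\,\cdot\,,\alpha)=k$ and $(\,\cdot\,,\alpha)=k+1$. Hence:

$$\text{if }\mu\text{ and }\mu+\delta\text{ lie in a common simplex, then }|(\delta,\alpha)|\le1\text{ for every root }\alpha.\tag{3}$$

### Part (a)

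**Step 1: a nearby integral point.**

By (B1), choose a chart $g$ containing $x_{n-1}$ such that $g\cdot\kappa=\xi_n(\kappa)$ for all $\kappa\in E^+$. Write $x_{n-1}=g\cdot\mu$. Then $x_0=g\cdot(\mu+\lambda_n)$.

Consider the vectors $\delta$ for which $\mu+\delta$ belongs to $P$ and lies in a common simplex with $\mu$. They form a nonempty finite set. Choose one with $|\delta|$ minimal and, subject to this, with $(\delta,\rho)$ maximal. We claim that

$$(\delta,\alpha_j)>-1\qquad\text{for every simple root }\alpha_j.\tag{4}$$

Otherwise $(\delta,\alpha_j)=-1$ by (3), and so $(\mu,\alpha_j)\in\mathbb Z$. The reflection in the hyperplane through $\mu$ orthogonal to $\alpha_j$ then preserves both $P$ and the triangulation. It replaces $\delta$ by $\delta+\alpha_j$, which has the same length and a larger pairing with $\rho$. This contradiction proves (4).

We also claim that

$$|\delta|<1\ \text{ in types }E_6,E_7,\qquad|\delta|\le1\ \text{ in type }E_8.\tag{5}$$

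If $\mu\in P$, then $\delta=0$. Otherwise $\mu$ is conjugate under $W\ltimes Q$ to some $\omega_j/m_j$ with $m_j>1$. It suffices to bound the distance from that vertex to an integral vertex of the fundamental simplex. The tables in [Bo] give the following values.

| type | $m_1,\dots,m_r$ | $(\omega_1,\omega_1),\dots,(\omega_r,\omega_r)$ |
|---|---|---|
| $E_6$ | $1,2,2,3,2,1$ | $\frac43,2,\frac{10}3,6,\frac{10}3,\frac43$ |
| $E_7$ | $2,2,3,4,3,2,1$ | $2,\frac72,6,12,\frac{15}2,4,\frac32$ |
| $E_8$ | $2,3,4,6,5,4,3,2$ | $4,8,14,30,20,12,6,2$ |

For $m_j>1$, the distance from $\omega_j/m_j$ to $0$ is less than $1$, with two exceptions where it equals $1$. These are $j=6$ in $E_7$ and $j=1$ in $E_8$. In the first case we use the integral vertex $\omega_7$ instead: $(\omega_6,\omega_7)=2$ gives $|\omega_6/2-\omega_7|^2=\frac12$. This proves (5).

**Step 2: following the first $n-1$ sides.**

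Since $\lambda_n$ is regular, $\lambda_n+\delta\in E^+$ by (3). Put
$$y_0=x_{n-1}+\xi_n(\lambda_n+\delta)=g\cdot(\mu+\delta+\lambda_n).$$
The first expression shows that $y_0$ is invariant. The second shows that it is integral and lies in a common simplex with $x_0$, at distance $|\delta|$ from it.

Put $y_i=y_{i-1}+\xi_i(\lambda_i)$ for $1\le i\le n-1$. By Lemma 6, the integral point $y_{n-1}$ lies in a common simplex with $x_{n-1}$, at distance $|\delta|$ from it.

**Step 3: closing the polygon.**

Every simplex lies in a sector. So by (B1) there is a chart $g'$ containing the simplex just found, with $g'\cdot\kappa=\xi_n(\kappa)$ for all $\kappa\in E^+$. Write
$$x_{n-1}=g'\cdot\mu',\qquad y_{n-1}=g'\cdot(\mu'+\delta'),\qquad|\delta'|=|\delta|.$$
Addition is independent of the chart, so $y_0=g'\cdot(\mu'+\lambda_n+\delta)$.

Put $\gamma=\delta-\delta'$. Since $y_0$ and $y_{n-1}$ are integral, $\gamma\in P$. By (4), and by (3) applied to $\delta'$, each integer $(\gamma,\alpha_j)$ is greater than $-2$. As $\lambda_n$ is regular, $\lambda_n+\gamma$ is dominant. In the chart $g'$ we read off
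$$y_0=y_{n-1}+\xi_n(\lambda_n+\gamma).$$
Proposition 10 gives $(\lambda_1,\dots,\lambda_{n-1},\lambda_n+\gamma)\in\mathcal S$.

The sum of any tuple in $\mathcal S$ lies in $Q$, so $\gamma\in Q$. By (5) and $|\gamma|\le2|\delta|$, we have $|\gamma|^2\le4$ in type $E_8$ and $|\gamma|^2<4$ in types $E_6$ and $E_7$. The lattice $Q$ is even, and its vectors of squared length $2$ are the roots. This proves (a).

### Part (b)

The module $V(\rho)$ is self-dual, so $(0,\rho,\rho,0,\dots,0)\in\mathcal S$. Hence $\boldsymbol\lambda+(0,\rho,\rho,0,\dots,0)$ belongs to $\overline{\mathcal S}$, and its third weight is regular. Applying (a) to that weight gives

$$\boldsymbol\lambda+(0,\rho,\rho+\gamma,0,\dots,0)\in\mathcal S\tag{6}$$

for some $\gamma$ as in (a).

The weights of $V(\zeta)$ are exactly the vectors of $Q$ of squared length at most $2$ for $E_6$ and $E_7$, and at most $4$ for $E_8$. Each such weight $\beta$ satisfies $(\beta,\alpha_j)\ge-2$ by the Cauchy–Schwarz inequality, so $2\rho+\beta$ is dominant. The Weyl character formula therefore gives
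$$V(\zeta)\otimes V(2\rho)\cong\bigoplus_\beta V(2\rho+\beta),$$
where $\beta$ runs over the weights of $V(\zeta)$ with multiplicity.

This representation is self-dual and contains $V(2\rho-\gamma)$. Thus $(\zeta,2\rho,2\rho-\gamma,0,\dots,0)\in\mathcal S$. Adding this tuple to (6) proves (b). ∎
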